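\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}

\title{Optimal Spectral Sketches\\ for the Laplacian and its Pseudoinverse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, how many bits are needed to sketch the quadratic form of a graph Laplacian or of its pseudoinverse. Suppose the graph has $n$ vertices and integer weights at most $W$, and each fixed query must be answered to relative error $\eps\ge 1/n$ with constant probability. The optimal size is $\Theta(n/\eps+n\log\log(nW))$ bits for the Laplacian and $\Theta(n/\eps+n\log n+n\log\log(nW))$ bits for the pseudoinverse. Both sketches can be built in nearly-linear time. This removes all the logarithmic factors multiplying $n/\eps$ in the bounds of Jambulapati and Sidford and of later work.

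We also show that a reweighted subgraph with $O(n\sqrt{\log(1/\delta)}/\eps)$ edges, computable in nearly-linear time, preserves the Laplacian form of any fixed vector with probability $1-\delta$. This bound is tight as well.
\end{abstract}

\section{Introduction}

The Laplacian $L_G$ of a weighted undirected graph $G$ is the symmetric matrix with quadratic form
\[
Q_G(x)=x^\top L_Gx=\sum_{uv\in E}w_{uv}(x_u-x_v)^2 .
\]
A spectral sparsifier preserves this form to within $1\pm\eps$ on all vectors at once, and $\Theta(n/\eps^2)$ edges is the right size for that task \cite{BSS}. Andoni et al.\ \cite{ACK} discovered that less space suffices if each vector need only be preserved with good probability.

\begin{definition}[Spectral Sketch]
Let $A$ denote $L_G$ or its pseudoinverse $L_G^+$. An $(\eps,\delta)$-sketch of $A$ of size $s$ is a random string of at most $s$ bits, computed from $G$, from which a fixed decoder evaluates a function $f$ such that for every $x\in\R^n$,
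\[
\Pr\big[\,|f(x)-x^\top Ax|\le\eps\, x^\top Ax\,\big]\ge1-\delta .
\]
\end{definition}

Any random bits needed by the decoder count toward the size. As in \cite{ACK}, its working memory does not. Our decoders use $\ot(n/\eps)$ working memory, as do those of \cite{JS}.

Andoni et al.\ proved that sketching $L_G$ requires $\Omega(n/\eps)$ bits. Jambulapati and Sidford \cite{JS} matched this up to polylogarithmic factors with a nearly-linear time construction, and obtained the same upper bound for $L_G^+$. Their analysis gives $O(n\eps^{-1}\log^{6.5}n)$ words. Later constructions \cite{CGP,JSSTZ,LWZ} output subgraphs. To our knowledge, all previous bounds that are linear in $1/\eps$ lose several factors of $\log n$, and they lose one more when words or edges are converted to bits.

We remove all of these losses and identify the additive terms that are necessary. Throughout, $G$ has $n$ vertices, $m$ edges and integer weights in $[1,W]$, and we assume $1/n\le\eps\le1/60$ and $0<\delta\le1/3$. Our main result is the following.

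\begin{theorem}[Sketching the Laplacian]\label{thm:main}
An $(\eps,\delta)$-sketch of $L_G$ with
\[
O\Big(\frac n\eps\log\frac1\delta+n\log\log(nW)\Big)
\]
bits and query time $\ot(n/\eps)$ can be constructed in $\ot(m)$ time. For every $W\ge1$ and every $\delta\ge\frac13(\eps n)^{-2}$, this size is optimal up to a constant factor, even if only cut queries $x\in\{0,1\}^n$ are allowed.
\end{theorem}

Thus for polynomial weights, constant $\delta$ and $\eps\le1/\log\log n$, the answer is $\Theta(n/\eps)$ bits. When $1/\eps=o(\log n)$, the sketch is too short even to describe a spanning tree of $G$. The pseudoinverse has the same leading term but a larger additive term.

\begin{theorem}[Sketching the Pseudoinverse]\label{thm:pinv}
An $(\eps,\delta)$-sketch of $L_G^+$ with
\[
O\Big(\frac n\eps\log\frac1\delta+n\log n+n\log\log(nW)\Big)
\]
bits and query time $\ot(n/\eps)$ can be constructed in $\ot(m)$ time. For every $W\ge1$ and every $\delta\ge\frac13(\eps n)^{-2}$, this size is optimal up to a constant factor.
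\end{theorem}

Taking $\delta=n^{-3}$ shows that, for polynomial weights, $O(n\eps^{-1}\log n)$ bits store all pairwise effective resistances to within $1\pm\eps$. The proof of Theorem~\ref{thm:main} passes through an optimal bound for sketches that are subgraphs.

\begin{theorem}[Graphical Sketches]\label{thm:graph}
In $\ot(m)$ time one can construct a random reweighted subgraph $H$ of $G$ with $O(n\sqrt{\log(1/\delta)}/\eps)$ edges such that each fixed $x$ satisfies $|Q_H(x)-Q_G(x)|\le\eps Q_G(x)$ with probability at least $1-\delta$. The number of edges is optimal up to a constant factor whenever $3\le\log(1/\delta)\le\min\{\eps^{-2},(\eps n)^2\}$.
\end{theorem}

At the upper end of this range the bound reaches $n/\eps^2$ or $n^2$, and a spectral sparsifier or $G$ itself can be used instead.

Section~\ref{sec:prelim} lists the tools we use, and Section~\ref{sec:approach} compares our approach with earlier ones. Section~\ref{sec:lap} proves the upper bounds of Theorems~\ref{thm:graph} and~\ref{thm:main}, and Section~\ref{sec:pinv} proves that of Theorem~\ref{thm:pinv}. The lower bounds are in Section~\ref{sec:lower}.

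\section{Preliminaries}\label{sec:prelim}

Logarithms are in base two, $n$ is sufficiently large, and $\ot$ hides factors polynomial in $\log(nW/\delta)$. Running times are expected times and assume $m\ge n$. They charge unit cost for real arithmetic, elementary functions, and uniform or Gaussian samples. Sketch sizes are worst-case numbers of bits. A positive integer $z$ is stored with a self-delimiting code of length $O(1+\log z)$.

We let $d=\Theta(1/\eps)$ be a power of four. It is enough to achieve relative error $O(1/d)$, since the constant in $d$ can then be increased.

Write $\one_u$ for a standard basis vector, $b_e=\one_u-\one_v$ for an arbitrarily oriented edge $e=uv$, and $\|x\|_M^2=x^\top Mx$. The \emph{incidence matrix} $B$ has rows $\sqrt{w_e}\,b_e^\top$, so that $B^\top B$ is the Laplacian. Degrees are unweighted unless we say otherwise. Each edge consists of two \emph{half-edges}, one at each endpoint.

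To \emph{split a graph to degree $\Delta$}, replace each vertex $u$ by $\lceil\deg(u)/\Delta\rceil$ copies and give each copy at most $\Delta$ of its half-edges. This adds at most $2m/\Delta$ vertices. It preserves the quadratic form if every copy of $u$ is assigned the value $x_u$.

A \emph{$\gamma$-sparsifier} of $G$ is a reweighted subgraph $H$ with $(1-\gamma)L_G\preceq L_H\preceq(1+\gamma)L_G$.

\begin{lemma}[Solvers and Sparsifiers]\label{lem:tools}
Each of the following can be done with failure probability $\delta/\mathrm{poly}(n)$.
\begin{enumerate}
\item Compute $y$ with $\|y-L_G^+b\|_{L_G}\le\xi\|L_G^+b\|_{L_G}$ in $\ot(m\log(1/\xi))$ time \cite{ST14}.
\item Compute a $\gamma$-sparsifier with $O(n\gamma^{-2}\log n)$ edges in $\ot(m)$ time \cite{SS}.
\item Compute a $\gamma$-sparsifier with $O(n\gamma^{-2})$ edges in $\ot(m\gamma^{-O(1)})$ time \cite{LS,JRT}.
\end{enumerate}
\end{lemma}

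Every edge of $G$ satisfies $b_eb_e^\top\preceq L_G$. At the cost of doubling $\gamma$, we may therefore delete sparsifier edges of weight below $\gamma/n^2$. The remaining weights are at most $2nW$. We describe linear solves as if they were exact; accuracy $\xi=(nW)^{-O(1)}$ always suffices.

A \emph{CountSketch} \cite{CCF} is a random matrix $S\in\R^{p\times k}$ with one nonzero entry in each row. The positions of these entries are uniform and pairwise independent. Their values are 4-wise independent signs, independent of the positions. With $k$ rounded up to a power of two, $S$ is described by $O(\log(pk))$ bits. For fixed $a,b\in\R^p$,
\begin{equation}\label{eq:cs}
\E\,a^\top SS^\top b=a^\top b,\qquad \mathrm{Var}\big[a^\top SS^\top b\big]\le\frac2k\|a\|^2\|b\|^2 .
\end{equation}

\section{Approach}\label{sec:approach}

\subsection{Previous Approaches}

\textbf{Sketching Laplacians.} The sketches of \cite{ACK,JS} decompose the graph into well-connected pieces. In each piece they store the degrees exactly and sample the edges, and Cheeger's inequality bounds the variance. Logarithmic factors come from the conductance of the pieces, the depth of the decomposition, the weight classes, and the names of the stored vertices.

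Chu et al.\ \cite{CGP} obtained subgraphs by sampling along short cycles. Jambulapati, Sachdeva, Sidford, Tian and Zhao \cite{JSSTZ} construct high-probability graphical sketches with $O(n\eps^{-1}\log^9n(\log\log n)^2)$ edges in nearly-linear time. For unweighted graphs and a given set $\mathcal K$ of queries, Lau, Wang and Zhou \cite{LWZ} deterministically find $O(n\eps^{-1}\log^3n\cdot\max\{1,\sqrt{\log(|\mathcal K|/n)}\})$ edges in polynomial time. These works also use expander decompositions.

Liu, Nguyen, Shah and Woodruff \cite{LNSW} recently gave an $\ot(n/\eps)$-bit streaming sketch, for cut queries only, that needs no decomposition. They assign an edge to a bucket according to the pair of hash values of its endpoints. We use this \emph{product bucketing} in Section~\ref{sub:encode}.

\textbf{Sketching Laplacian Pseudoinverses.} The reduction of \cite{JS} combines a sketch of $L_G$ with a $\sqrt\eps$-sparsifier. Writing down the edges of this sparsifier already takes order $n\eps^{-1}\log n$ bits, so an optimal sketch of $L_G$ does not by itself give an optimal sketch of $L_G^+$.

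\subsection{Our Approach}

\textbf{Using Fewer Edges.} We replace expansion by a property that always holds. If every vertex is averaged over $k$ distinct neighbors, the averaging operator has squared Frobenius norm $n/k$. The averaged part of a query therefore varies little across most edges. What remains is controlled by the degrees, as it would be in an expander. We then delete and double edges by partial coloring, in the spirit of Reis and Rothvoss \cite{RR}. The coloring comes from a walk that preserves the Gaussian measure, an idea of Liu, Sah and Sawhney \cite{LSS}.

\textbf{Using Fewer Bits per Edge.} To evaluate a signed sum of differences $x_u-x_v$, the decoder needs the signed endpoints but not the way they are paired. Product bucketing combined with an edge coloring lets each endpoint name its bucket in $O(1)$ bits on average, provided that most edges at a vertex have similar weights. We arrange this by sliding light half-edges along heavy edges, which refines the familiar contraction of heavy edges \cite{ST11}. Sliding across a large weight gap causes negligible error. For smaller gaps we correct the error with a telescoping sum of coarser sketches.

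\textbf{Sketching the Pseudoinverse.} We write $L_G^+$ in the edge coordinates of a linear-size sparsifier and show that only $O(n/t)$ entries exceed $t$ in absolute value, for every $t>0$. Any such matrix can be compressed to $O(n/\eps)$ bits. The estimate is related to the localization of electrical flows \cite{SRS}. Its proof is a symmetric variant of the divisible sandpile \cite{LP} and of local push \cite{ACL}. Li and Yang \cite{LY} use the single-source version to localize potentials, and Ouyang, Spector and Stockdale \cite{OSS} use a similar obstacle decomposition to prove a weak-type inequality. The symmetry of our variant is what gives an error bound in Frobenius norm.

\section{Sketching Laplacians}\label{sec:lap}

Section~\ref{sub:graph} reduces the number of edges to $O(nd)$. Section~\ref{sub:encode} gives the encoding, and Section~\ref{sub:small} applies it to graphs with weights $d^{O(1)}$. Section~\ref{sub:general} reduces the general case to that one.

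\subsection{Sketching by Subgraphs}\label{sub:graph}

The upper bound in Theorem~\ref{thm:graph} follows by iterating one step.

\begin{lemma}[Removing a Constant Fraction of the Edges]\label{lem:round}
Let $H$ be a simple weighted graph with $n$ vertices and $m\ge8n$ edges. In $\ot(m)$ time we can delete at least $m/48$ edges and double the weights of some others, obtaining a graph $H'$ with the following property. Conditioned on a preprocessing event of probability $1-\delta/\mathrm{poly}(n)$, for every $x$ and $t>0$,
\[
\Pr\Big[|Q_{H'}(x)-Q_H(x)|>Ct\,\frac nm\,Q_H(x)\Big]\le44e^{-t^2},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:graph}]
Apply the lemma until at most $M=C_1n\sqrt{\log(1/\delta)}/\eps$ edges remain. In a round that starts with $m_i>M$ edges, take $t_i^2=(m_i/M)\ln(C_2/\delta)$. In every execution the $m_i$ decrease geometrically. For a large constant $C_2$, the conditional failure probabilities $44(\delta/C_2)^{m_i/M}$ thus sum to at most $\delta/2$. So do the probabilities that preprocessing fails. The relative errors sum to
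\[
\sum_iCt_i\frac n{m_i}=O\big(n\sqrt{\log(1/\delta)}/M\big)\le\eps/2
\]
when $C_1$ is large, and so they compound to at most $\eps$.
\end{proof}

This argument works for every $\eps\le1/2$. It multiplies each surviving weight by a power of two that is at most $(2+m/n)^{O(1)}$. We will use both facts later.

To prove Lemma~\ref{lem:round}, we first choose a weight scale for each vertex.

\begin{lemma}[Vertex Scales]\label{lem:peel}
Given a simple weighted graph on $N$ vertices and an integer $k\ge1$, we can find numbers $t_u\ge0$ in nearly-linear time such that:
\begin{enumerate}
\item every $u$ with $t_u>0$ has a set $\Gamma(u)$ of $k$ neighbors $v$ with $w_{uv}\ge t_u$ and $t_v\ge t_u$;
\item all but at most $kN$ edges $uv$ satisfy $w_{uv}\le\min\{t_u,t_v\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Repeatedly delete a vertex of degree less than $k$, together with its edges. Whenever there is no such vertex, \emph{prune} a lightest remaining edge. The pruned weights are nondecreasing. Let $t_u$ be the weight of the last edge pruned before $u$ is deleted, or $0$ if there is none. Just before that pruning, $u$ has at least $k$ neighbors, and all of them satisfy the conditions of the first claim. Every pruned edge satisfies the inequality of the second claim, and vertex deletions remove at most $kN$ edges.
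\end{proof}

Now let $H$ be as in Lemma~\ref{lem:round}. Split it to degree $\Delta=\lceil2m/n\rceil$, which leaves at most $2n$ vertices. Apply Lemma~\ref{lem:peel} with $k=\lfloor m/(4n)\rfloor$, and note that $\Delta=O(k)$. The set $E_0$ of edges with $w_{uv}\le\min\{t_u,t_v\}$ has size at least $m/2$.

We work on the vertex set $U=\{u:t_u>0\}$. Let $L$ be the Laplacian of the graph induced on $U$, let $L_0$ be the Laplacian of $E_0$, and let $T=\mathrm{diag}(t_u)$. Define the averaging operator $(Px)_u=\frac1k\sum_{v\in\Gamma(u)}x_v$. We have
\begin{equation}\label{eq:basic}
L_0\preceq L,\qquad L_0\preceq2\Delta T,\qquad \|x-Px\|_T^2\le\frac2k\,x^\top Lx .
\end{equation}
The second inequality uses $w_{uv}(x_u-x_v)^2\le2t_ux_u^2+2t_vx_v^2$ on $E_0$. The third uses $t_u(x_u-(Px)_u)^2\le\frac1k\sum_{v\in\Gamma(u)}w_{uv}(x_u-x_v)^2$.

Since $P$ fixes $\ker L$, we have $P^\top b_e\perp\ker L$ for $e\in E_0$. We may therefore define
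\[
\tau_e=w_e\,b_e^\top PL^+P^\top b_e=\max_{x\notin\ker L}\frac{w_e(b_e^\top Px)^2}{x^\top Lx}.
\]

\begin{lemma}[Averaging Reduces Leverage]\label{lem:lev}
$\sum_{e\in E_0}\tau_e=O(n/k)$.
\end{lemma}

\begin{proof}
Choose a $T$-orthonormal basis $x_1,x_2,\dots$ of $\R^U$ with $Lx_i=\lambda_iTx_i$, and put $p_i=\|Px_i\|_T^2$. Then
\[
\sum_{e\in E_0}\tau_e=\sum_{\lambda_i>0}\frac{\|Px_i\|_{L_0}^2}{\lambda_i},
\qquad
\sum_ip_i=\|T^{1/2}PT^{-1/2}\|_F^2=\sum_{u}\sum_{v\in\Gamma(u)}\frac{t_u}{k^2t_v}\le\frac{2n}k .
\]
It suffices to show that the $i$th term of the first sum is $O(p_i)$. If $\lambda_i\ge k/8$, the term is at most $16\Delta p_i/k$ by \eqref{eq:basic}. If $\lambda_i<k/8$, then $\|x_i-Px_i\|_T\le1/2$, and hence $p_i\ge1/4$. In this case the term is $O(1)=O(p_i)$, because
\[
\|Px_i\|_{L_0}^2\le2\|x_i\|_{L_0}^2+2\|x_i-Px_i\|_{L_0}^2\le(2+8\Delta/k)\lambda_i .\qedhere
\]
\end{proof}

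\begin{proof}[Proof of Lemma~\ref{lem:round}]
\emph{Choosing the edges.} We have $\tau_e=w_e\|BL^+P^\top b_e\|^2$, where $B$ is the incidence matrix for $L$. As in \cite{SS}, a Johnson--Lindenstrauss projection estimates all $\tau_e$ within a factor of two, using $O(\log(n/\delta))$ solves in $L$ and products with $P$. The preprocessing event is that these estimates are correct. Let $F$ consist of the $\lceil|E_0|/2\rceil\ge m/4$ edges of $E_0$ with the smallest estimates. By Lemma~\ref{lem:lev}, every $e\in F$ has $\tau_e=O(n/(km))=O(k^{-2})$.

\emph{Linearizing the query.} For $e=uv\in F$, define a vector in $\R^{U\cup F}$ by
\[
\phi_e=\frac{w_e}{t_u}\one_u+\frac{w_e}{t_v}\one_v+\one_e .
\]
It has three nonzero entries and norm at most $\sqrt3$. Given a query $x$, let $h=x-Px$ and define $\psi\in\R^{U\cup F}$ by
\[
\psi_u=t_uh_u^2,\qquad \psi_e=-2w_eh_uh_v+w_e\,(b_e^\top Px)\,\big(b_e^\top(x+h)\big).
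\]
Since $Px=x-h$, we get $\langle\phi_e,\psi\rangle=w_e(b_e^\top x)^2$. Using $w_e^2\le t_ut_v$ and the fact that the graph is simple,
\[
\|\psi\|^2\le\|h\|_T^4+4\|h\|_T^4+2\Big(\max_{e\in F}\tau_e\Big)(x^\top Lx)\,\|x+h\|_{L_0}^2 .
\]
By \eqref{eq:basic}, it follows that $\|\psi\|=O(x^\top Lx/k)=O(n/m)\,Q_H(x)$.

\emph{Choosing the signs.} Let $\varphi$ be the standard Gaussian density on $\R^{U\cup F}$, and draw $g$ from it. Process the edges $e\in F$ in a fixed order. Pick a uniform sign $s$. With probability $\min\{1,\varphi(g+s\phi_e)/\varphi(g)\}$, set $s_e=s$ and replace $g$ by $g+s\phi_e$. Otherwise set $s_e=0$. Give $e$ the new weight $(1+s_e)w_e$. Each step takes constant time and does not depend on $x$.

These are Metropolis steps, so $g$ remains a standard Gaussian throughout. The change in the quadratic form is
\[
\sum_{e\in F}s_e\langle\phi_e,\psi\rangle=\langle g_{\rm end},\psi\rangle-\langle g_{\rm start},\psi\rangle .
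\]
By a union bound, its absolute value exceeds $2\sqrt2\,t\|\psi\|$ with probability at most $4e^{-t^2}$. Moreover,
\[
\Pr[s_e=-1]=\frac12\int\min\{\varphi(g),\varphi(g-\phi_e)\}\,dg=\Pr\big[N(0,1)\ge\|\phi_e\|/2\big]>\frac16 .
\]
Hence at least $|F|/12\ge m/48$ edges are deleted with probability at least $1/11$. We rerun the walk from scratch until this happens. The conditioning multiplies the tail bound by at most $11$.
\end{proof}

\subsection{Encoding Half-Edges}\label{sub:encode}

Let $E$ be a set of oriented edges with weights in $\{2^i:0\le i<J\}$. A \emph{placement} assigns each half-edge to one of $N$ vertices; loops and parallel edges are allowed. The \emph{gradient} of a query $x$ under a placement is the vector $a\in\R^E$ with $a_e=\sqrt{w_e}(x_{\mathrm{head}(e)}-x_{\mathrm{tail}(e)})$.

We sketch the difference between two placements. Put two half-edges in the same \emph{group} if they have the same weight and are assigned to a common vertex in each placement. The \emph{spread} of the two placements is $\sigma=\sum_g\sqrt{|g|}$, summed over the groups. Merging groups or removing half-edges can only decrease this sum.

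\begin{lemma}[Half-Edge Encoding]\label{lem:encode}
For every integer $r\ge J$, there is a random string of expected length $O(N+|E|+\sigma\sqrt r)$ with the following property. If $x$ has gradients $a$ and $a'$ under the two placements, the string gives an estimate of $\|a\|^2-\|a'\|^2$ with expected absolute error at most
\[
\frac2r\,\|a-a'\|\,\|a+a'\| .
\]
The string is built in time nearly linear in $N+|E|$ and queried in time nearly linear in its length.
\end{lemma}

\begin{proof}
Discard every edge whose two half-edges are in the same group, since it has $a_e=a'_e=0$. Divide each group into \emph{slots} of exactly $r$ half-edges and at most one smaller slot. Give each slot $p$ an independent uniform hash value $h(p)\in\{1,\dots,r\}$.

The \emph{type} of an edge between slots $p$ and $q$ consists of its weight and the unordered pair $\{h(p),h(q)\}$. Color the edges greedily with positive integers so that edges of the same type that share a slot get different colors. The \emph{bucket} of an edge is its type together with its color. Edges that share a slot are never in the same bucket. Any other two edges are in the same bucket with probability at most $2/r^2$. Finally, give each edge an independent sign $s_e$, and label its head $s_e$ and its tail $-s_e$.

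\emph{What is stored.} The \emph{record} of a slot $p$ contains the exponent of its weight, the value $h(p)$, and the set of hash values of adjacent slots. For each value in that set, it also contains a string over $\{+,-,0\}$, indexed by colors and ending at the last color used. This string gives the labels of the half-edges in $p$ that lead to slots with that hash value. For each placement we go through the $N$ vertices in order and list the records of the slots located there. No vertex is ever named.

Suppose $p$ has $k\le r$ half-edges. The exponent and $h(p)$ take $O(\log(2r))$ bits. Coded by gaps, the set of hash values takes $O(k\log(2r/k))$ bits. If $\mu$ edges join $p$ to $q$, their colors are at most $\mu+X$, where $X$ counts the other edges of their type at $p$ or $q$. There are at most $2r$ candidates and each has this type with probability $1/r$, so $\E X\le2$. Summing over $q$, the strings of $p$ have expected total length at most $3k$.

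The record therefore has expected length $O(\sqrt{kr})$. A group $g$ costs $O(|g|+\sqrt{|g|r})$, and summing over groups proves the length bound.

\emph{How a query is answered.} The records determine the bucket, label and vertex of every half-edge in each placement. So the decoder can compute $Y_\beta=\sum_{e\in\beta}s_ea_e$ and $Y'_\beta=\sum_{e\in\beta}s_ea'_e$ for every nonempty bucket $\beta$. It returns $\sum_\beta\big(Y_\beta^2-(Y'_\beta)^2\big)$.

Put $y=a-a'$ and $z=a+a'$. The error is the sum of $s_es_f(y_ez_f+y_fz_e)$ over unordered pairs of distinct edges in a common bucket. Its second moment is at most
\[
\frac2{r^2}\sum_{\{e,f\}}(y_ez_f+y_fz_e)^2\le\frac4{r^2}\|y\|^2\|z\|^2 .\qedhere
\]
\end{proof}

If the second placement puts all half-edges on one vertex, then $a'=0$ and the lemma estimates $\|a\|^2$.

\subsection{Sketching Graphs with Small Weights}\label{sub:small}

With $O(nd)$ edges and $r=d$, Lemma~\ref{lem:encode} uses $O(nd)$ bits if the spread is $O(n\sqrt d)$. This can fail when the edges at a vertex have many different weights. We repair it by moving the lighter half-edges onto a small set of vertices.

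\begin{lemma}[Sketching with Small Weights]\label{lem:small}
Let $K$ be a simple graph with $N=O(n)$ vertices, at most $nd^{O(1)}$ edges, and positive integer weights at most $d^{O(1)}$. There is a sketch of $O(nd)$ bits that estimates $Q_K(x)$ to relative error $O(1/d)$ with probability at least $0.9$, for each $x$. It is built in nearly-linear time and queried in $\ot(nd)$ time.
\end{lemma}

\begin{proof}
\emph{Sparsifying.} For $j\ge0$, let $K_j$ contain the edges whose $j$th binary digit below the leading digit is $1$, each weighted by the value of that digit. There are $O(\log d)$ such graphs, their forms sum to $Q_K$, and $Q_{K_j}\le2^{-j}Q_K$. Apply Theorem~\ref{thm:graph} to $K_j$ with error $\min\{1/2,2^{j/2}/d\}$ and failure probability $2^{-j}/100$. The union $H$ of the outputs has
\[
\sum_jO\big(n\sqrt{j+1}\,(2^{-j/2}d+1)\big)=O(nd)
\]
edges, and $Q_H(x)=(1\pm O(1/d))Q_K(x)$ with probability at least $0.98$.

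As long as $H$ has two parallel edges of equal weight, merge them into one. The weights then lie in $\{2^i:0\le i<J\}$, where $2\le J=O(\log d)$. We condition on $H$ and write $Q=Q_H(x)$.

\emph{Moving half-edges.} The \emph{class} $(u,i)$ consists of the $k_{u,i}$ half-edges of weight $2^i$ at $u$. They lead to distinct neighbors. Call the class \emph{large} if $k_{u,i}\ge J^2$. If $u$ has a large class, let $i_u$ maximize $k_{u,i}2^{i/2}$ among its large classes. A half-edge in a large class $(u,i)$ with $i<i_u$ has \emph{gap} $i_u-i$. All other half-edges have gap zero.

Give the vertices independent uniform priorities in $[0,1]$. Let $\pi(u)$ be the neighbor of least priority reached by the class $(u,i_u)$. It is uniform among these neighbors. There are $N/J$ vertices of priority at most $1/J$ in expectation, so
\begin{equation}\label{eq:hubs}
\E\,|\mathrm{image}(\pi)|\le N/J+N(1-1/J)^{J^2}\le2N/J .
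\end{equation}

For $0\le j\le J$, let $H_j$ be the placement in which every half-edge of gap greater than $j$ is moved from its vertex $u$ to $\pi(u)$. Let $a_j$ be the gradient of $x$ under $H_j$. Since $H_J=H$,
\[
Q=\|a_0\|^2+\sum_{j=1}^J\big(\|a_j\|^2-\|a_{j-1}\|^2\big).
\]
We encode term $j$, for $0\le j\le J$, by Lemma~\ref{lem:encode} with $r_j=\lceil2^{-j/16}d\rceil+J$. For $j\ge1$ we include only the edges that have a half-edge of gap $j$, since the others cancel. Each edge thus occurs in at most three terms.

\emph{Error.} A class of gap $j\ge1$ at $u$ has at most $2^{j/2}k_{u,i_u}$ half-edges. Its total weight is therefore at most $2^{-j/2}$ times that of the class $(u,i_u)$. Since $\pi(u)$ is uniform and an edge has two half-edges,
\[
\E\|a_j-a_{j-1}\|^2\le2\cdot2^{-j/2}\sum_u\ \sum_{uv\in(u,i_u)}2^{i_u}(x_u-x_v)^2\le4\cdot2^{-j/2}Q .
\]
By Markov's inequality, $\sum_j2^{j/4}\|a_j-a_{j-1}\|^2=O(Q)$ with probability $0.99$. On this event $\|a_j-a_{j-1}\|=O(2^{-j/8}\sqrt Q)$ and $\|a_j\|=O(\sqrt Q)$ for all $j$. Term $j$ then has expected absolute error $O(2^{-j/16}Q/d)$. So the total error is $O(Q/d)$ with conditional probability $0.99$.

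\emph{Size.} We bound the spread $\sigma_j$ of term $j$ in four parts.
\begin{itemize}
\item The classes that are not large contribute at most $NJ\cdot J=O(n\sqrt d)$.
\item A large class with $i\ge i_u$ has $k_{u,i}\le2^{-(i-i_u)/2}k_{u,i_u}$. These classes contribute $O(\sum_u\sqrt{k_{u,i_u}})=O(n\sqrt d)$, by Cauchy--Schwarz.
\item At most $Nj$ classes have gap between $1$ and $j$. They contribute $O(n\sqrt{jd})$.
\item The half-edges of gap greater than $j$ form at most $J\,|\mathrm{image}(\pi)|$ groups. By \eqref{eq:hubs} they contribute $O(n\sqrt d)$ in expectation.
\end{itemize}
Thus $\E\sigma_j=O(n\sqrt{(j+1)d})$, and the expected total length is
\[
O(NJ+nd)+O(n\sqrt d)\sum_{j=0}^J\sqrt{j+1}\,\big(2^{-j/32}\sqrt d+\sqrt J\big)=O(nd).
\]
If the length exceeds $100$ times this bound, we store a failure symbol instead. The total failure probability is at most $0.05$.
\end{proof}

\subsection{Sketching General Graphs}\label{sub:general}

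The last ingredient is a reduction that holds for all queries simultaneously.

\begin{lemma}[Reduction to Small Weights]\label{lem:reduce}
In $\ot(m)$ time we can compute a graph $K$ as in Lemma~\ref{lem:small} and a table of $O(n\log\log(nW))$ bits. The table describes a map $x\mapsto z$ in which each coordinate of $z$ is a coordinate of $x$ times a power of two. With probability at least $1-\delta/2$, all $x$ satisfy $Q_K(z)=(1\pm O(1/d))Q_G(x)$.
\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Store the table once, along with $O(\log(1/\delta))$ independent sketches of $K$ from Lemma~\ref{lem:small}. Given $x$, compute $z$ and return the median of the estimates of $Q_K(z)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
Compute a $(1/d)$-sparsifier, using part 3 of Lemma~\ref{lem:tools} if $d\le\log n$ and part 2 otherwise. It has at most $nD$ edges for an integer $D=O(d^3)$. Let $\rho$ be the least power of four with $\rho\ge8Dd^2$. Divide the weights into $O(\log(nW))$ \emph{windows} $[\rho^i,\rho^{i+1})$.

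We treat even and odd $i$ separately. Let $H$ be the graph formed by the windows of one parity, and number these windows $1,2,\dots$ from heaviest to lightest. If $f$ lies in window $k$ and $e$ lies in window $l>k$, then $w_e\le\rho^{-(l-k)}w_f$.

Initially all half-edges are \emph{free}. For $k=1,2,\dots$, do the following.
\begin{enumerate}
\item Let $H'_k$ consist of the edges of window $k$ in their current positions, without loops. Let $V_k$ be its set of non-isolated vertices.
\item Two-color a spanning forest of $H'_k$, and let $M_k\subseteq V_k$ be the larger color class. For each $u\in M_k$, choose an edge $f(u)$ of $H'_k$ from $u$ to $V_k\setminus M_k$.
\item For each $u\in M_k$ and each $l>k$, consider the free half-edges of window $l$ at $u$. If there are at least $D$ of them, \emph{freeze} them at $u$ permanently. Otherwise move them to the other end of $f(u)$.
\end{enumerate}
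Each iteration takes $\ot(m)$ time. Let $H'$ be the union of the graphs $H'_k$.

\emph{Number of vertices.} Let $A_k$ be the set of vertices that hold a free half-edge of some window $l\ge k$ at the start of iteration $k$. Let $F_k$ be the set of vertices that hold frozen half-edges of window $k$. Each vertex of $F_k$ holds at least $D$ of them, so $\sum_k|F_k|\le2n$. By construction,
\[
V_k\subseteq A_k\cup F_k,\qquad A_{k+1}\subseteq(A_k\cup F_k)\setminus M_k .
\]
Hence $|V_k|/2\le|M_k|\le|A_k|-|A_{k+1}|+|F_k|$. Summing gives $\sum_k|V_k|\le6n$.

\emph{Error.} Consider a half-edge of weight $w$ in window $l$ that moves from $u$ to $u'$ over the whole process. It crosses at most one edge $f_k$ of each $H'_k$ with $k<l$. Since $\sum_{k<l}2^{-(l-k)}\le1$, Cauchy--Schwarz gives
\[
w(x_u-x_{u'})^2\le\sum_{f_k\text{ crossed}}(2/\rho)^{l-k}\,w_{f_k}(b_{f_k}^\top x)^2 .
\]
Each edge of $H'$ is crossed by fewer than $D$ half-edges from each later window. So the gradients $a$ and $a'$ of $x$ before and after the process satisfy
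\[
\|a-a'\|^2\le2D\sum_{j\ge1}(2/\rho)^j\,\|a'\|^2\le\frac{8D}\rho\|a'\|^2\le\frac{\|a'\|^2}{d^2}.
\]
It follows that $Q_{H'}(x)=(1\pm O(1/d))Q_H(x)$ for every $x$.

\emph{Rescaling.} Take the vertex-disjoint union of all the graphs $H'_k$, over both parities, and split it to degree $D$. It has at most $14n$ vertices, each a copy of a vertex of $G$. In the part coming from the window $[\rho^i,\rho^{i+1})$, divide the weights by $\rho^i/d$, and assign the value $\sqrt{\rho^i/d}\;x_v$ to each copy of $v$. This defines $z$.

All weights now lie in $[d,d\rho)$, so rounding them down to integers causes relative error at most $1/d$. Merging parallel edges gives a simple graph $K$ with weights at most $Dd\rho=d^{O(1)}$. The table lists, for each vertex of $G$ in order, the window index $i$ of each of its copies. We number the vertices of $K$ in the same order. Each index takes $O(\log\log(nW))$ bits.
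\end{proof}

\section{Sketching the Pseudoinverse}\label{sec:pinv}

We now prove the upper bound in Theorem~\ref{thm:pinv}. Write $L=L_G$. We first show that $L^+$ is close to a sparse matrix in suitable coordinates, and then show how to compress such matrices.

\begin{lemma}[Sparse Approximation of the Pseudoinverse]\label{lem:sand}
Let $H$ be a graph with $\mu$ edges, incidence matrix $B$, and the same connected components as $G$. Suppose $L_H\preceq CL$. For every real $s>0$ we can write $BL^+B^\top=Y+Y'$, where $Y$ has at most $2\mu s$ nonzero entries and $\|Y'\|_F^2\le8C^2\mu/s$.
\end{lemma}

\begin{proof}
Choose one vertex in each component. Delete the corresponding rows and columns of $L$ to get $M$, and the corresponding columns of $B$ to get $B_0$. The matrix $M$ is positive definite, has nonpositive off-diagonal entries, and has nonnegative row sums. Also $BL^+B^\top=B_0M^{-1}B_0^\top$ and $B_0^\top B_0\preceq CM$.

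For each remaining vertex $v$, let $\theta_v=\deg_H(v)/s>0$. Put $\alpha=\min_v\theta_v/M_{vv}$. We build a symmetric matrix $Z$, starting from zero, and write $R=I-ZM$. Repeat the following step for as long as possible:
\begin{quote}
Find $u$ and $v$, possibly equal, with $R_{uv}\ge2\theta_v$ and $R_{vu}\ge2\theta_u$. Increase the common value $Z_{uv}=Z_{vu}$ by $\alpha$.
\end{quote}
The only entries of $R$ that decrease are $R_{uv}$ and $R_{vu}$, and they decrease by at most $\theta_v$ and $\theta_u$ respectively. No row sum of $R$ increases. Hence $R$ stays nonnegative with row sums at most $1$, and $Z_{uv}>0$ implies $R_{uv}\ge\theta_v$. The process stops, because $Z=(I-R)M^{-1}$ stays bounded.

Let $Y=B_0ZB_0^\top$. For each $u$, the bound on the row sum gives $\sum_{v:Z_{uv}>0}\deg_H(v)\le s$. So the number of nonzero entries of $Y$ is at most
\[
\sum_{u,v:\,Z_{uv}>0}\deg_H(u)\deg_H(v)\le2\mu s .
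\]

When the process stops, every pair has $R_{uv}<2\theta_v$ or $R_{vu}<2\theta_u$. The symmetric matrix $I-M^{1/2}ZM^{1/2}$ is similar to $R$. Therefore
\[
\|I-M^{1/2}ZM^{1/2}\|_F^2=\sum_{u,v}R_{uv}R_{vu}\le\sum_{u,v}(2\theta_vR_{vu}+2\theta_uR_{uv})\le4\sum_v\theta_v\le\frac{8\mu}s .
\]
We obtain $Y'$ from this matrix by multiplying on the left by $B_0M^{-1/2}$ and on the right by its transpose. Each factor has operator norm at most $\sqrt C$.
\end{proof}

The decomposition is used only in the analysis and is never computed. Its role is to verify the hypothesis of the next lemma.

\begin{lemma}[Compressing a Vector with Few Large Entries]\label{lem:weak}
Let $v$ be a random vector whose dimension and entries are bounded by $\mathrm{poly}(n)$. Suppose that
\[
\E\,\#\{i:|v_i|>t\}=O(n/t)\qquad\text{for all }t>0 .
\]
Then $v$ has a randomized encoding of expected length $O(nd)$ from which $\langle v,q\rangle$ can be estimated with expected absolute error $O(1/d)\sqrt{\E\|q\|^2}$. The vector $q$ may be correlated with $v$, provided that $(v,q)$ is independent of the randomness of the encoder. Encoding and decoding take time nearly linear in $nd$ plus the dimension.
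\end{lemma}

\begin{proof}
Write $v=\sum_{j\ge0}v^{(j)}$. Here $v^{(0)}$ holds the entries of magnitude at most $1/d$, and for $j\ge1$, $v^{(j)}$ holds the $a_j$ entries of magnitude in $(2^{j-1}/d,2^j/d]$. There are $O(\log n)$ levels. The hypothesis gives $\E a_j=O(2^{-j}nd)$ for $j\ge1$, and
\[
\E\|v^{(j)}\|^2=O(2^jn/d)\qquad\text{for all }j\ge0 .
\]
For $j=0$ this follows from $\int_0^{1/d}2t\cdot O(n/t)\,dt=O(n/d)$.

Let $S_j$ be a CountSketch with $\Theta(8^jnd)$ columns. Round each entry of $S_j^\top v^{(j)}$, independently and without bias, to an adjacent multiple of $\eta_j=2^{-j}/d$. Store the resulting integer multipliers and the seed of $S_j$. The decoder takes the inner product of the rounded vector with $S_j^\top q$ and sums over $j$.

Given $v$ and $q$, the error at level $j$ has second moment at most $\big(2\|v^{(j)}\|^2/(8^jnd)+\eta_j^2\big)\|q\|^2$, by \eqref{eq:cs}. By Cauchy--Schwarz, its expected absolute value is $O(2^{-j}/d)\sqrt{\E\|q\|^2}$. Summing over $j$ proves the error bound.

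At level $0$ we store $O(nd)$ integers whose squares have expected sum $O(nd)$. This takes $O(nd)$ bits in expectation. At level $j\ge1$ at most $a_j$ integers are nonzero, and we store them together with the gaps between their positions. Their magnitudes sum to at most $(4^j+1)a_j$, and the gaps sum to $O(8^jnd)$. Since $\log z\le4j+z/16^j$, this takes $O(ja_j+2^{-j}nd+1)$ bits. These costs have expected sum $O(nd)$. The seeds take $O(\log^2n)$ bits.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:pinv}]
Let $\ell=\lceil\log(nW)\rceil$. In each of the two cases below, we store one sparsifier $H$. Given $H$, we then construct a string of expected length $O(nd)$ that answers a fixed query $b$ to relative error $O(1/d)$ with probability $0.9$. The theorem follows by capping this length at $100$ times its bound and taking the median of $O(\log(1/\delta))$ independent copies. The decoder knows the components of $G$ from $H$, so it can first project $b$ onto the range of $L$.

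\emph{Case 1: $d\le\ell^5$.} Take a $(1/4)$-sparsifier with $O(n)$ edges and round its weights to powers of two. The resulting graph $H$ takes $O(n\log n+n\log\ell)$ bits, and $L_H$ is within constant factors of $L$. Let $B$ be its incidence matrix and let $X=BL^+B^\top$, so that $\|X\|=O(1)$. The decoder computes $y=BL_H^+b$. Since $B^\top y=b$,
\[
y^\top Xy=b^\top L^+b,\qquad\|y\|^2=b^\top L_H^+b=O(b^\top L^+b).
\]

Draw and store a CountSketch $S$ with $d^2$ columns, and compute $V=XS$ using $d^2$ solves in $L$. Let $q=y(S^\top y)^\top$. By \eqref{eq:cs}, the entrywise inner product $\langle V,q\rangle=y^\top XSS^\top y$ differs from $y^\top Xy$ by $O(\|y\|^2/d)$ in expectation, and $\E\|q\|_F^2=\|y\|^4$.

For $t>0$, apply Lemma~\ref{lem:sand} with $s=1/t$ and write $V=YS+Y'S$. The matrix $YS$ has $O(n/t)$ nonzero entries, and $\E\|Y'S\|_F^2=\|Y'\|_F^2=O(nt)$. So the expected number of entries of $V$ with magnitude above $t$ is $O(n/t)$. Small solver errors do not affect this bound, since it is trivial for $t\le d^{-2}$.

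We encode $V$ by Lemma~\ref{lem:weak} and estimate $\langle V,q\rangle$. The expected absolute error is $O(1/d)\,b^\top L^+b$, and Markov's inequality gives the required guarantee. The construction takes $\ot(md^2)=\ot(m)$ time, and a query takes $\ot(nd^2)=\ot(n)$ time.

\emph{Case 2: $d>\ell^5$.} The method of Case 1 still has the right size but is too slow. We instead use the reduction of \cite{JS} with a cruder sparsifier, and also estimate the remainder that it discards. Let $H$ be a $\gamma$-sparsifier with $\gamma^2=\ell^2/d$, from part 2 of Lemma~\ref{lem:tools}. With $O(\ell)$ bits for each edge and its rounded weight, it takes $O(nd)$ bits. For $y=L_H^+b$ and $r=b-Ly=(L_H-L)y$, expanding $r^\top L^+r$ gives
\[
b^\top L^+b=2b^\top y-y^\top Ly+r^\top L^+r .
\]
Here $y^\top Ly=O(b^\top L^+b)$ and $r^\top L^+r=O(\gamma^2)\,b^\top L^+b$.

The decoder computes the first term directly. For the second term we store an independent sketch from Theorem~\ref{thm:main}, with error $O(1/d)$ and failure probability $0.01$. It has $O(nd+n\log\ell)=O(nd)$ bits.

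For the third term, let $B_G$ be the incidence matrix of $G$, and let $s_1,\dots,s_{\ell^4}$ be independent uniform sign vectors. Store the vectors $z_i=(L_H-L)L^+B_G^\top s_i$. Then $(z_i^\top y)^2=(s_i^\top B_GL^+r)^2$ has mean $r^\top L^+r$ and variance at most $2(r^\top L^+r)^2$. The average of these $\ell^4$ values has standard deviation
\[
O(\gamma^2/\ell^2)\,b^\top L^+b=O(1/d)\,b^\top L^+b .
\]
The nonzero eigenvalues of $L$ lie in $[n^{-2},2nW]$, so $O(\ell)$ bits per coordinate of $z_i$ suffice. These vectors take $O(n\ell^5)=O(nd)$ bits. The construction takes $\ot(m)$ time, and a query takes $\ot(nd)$ time.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

For the first two lemmas we choose a random graph and bound from below the mutual information between the graph and its sketch. This information is at most the size of the sketch plus one. We write $h$ for the binary entropy function. The first lemma extends the $\Omega(n/\eps)$ bound of \cite{ACK}.

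\begin{lemma}[The Leading Term]\label{lem:lb1}
If $\delta\ge\frac13(\eps n)^{-2}$, then $(\eps,\delta)$-sketches of unweighted graphs need $\Omega(n\eps^{-1}\log(1/\delta))$ bits, both for cut queries to $L_G$ and for queries to $L_G^+$.
\end{lemma}

\begin{proof}
Let $k=\lfloor1/(60\eps)\rfloor$, and let $q\ge2$ be an integer with $4kq\le n$. Take $g=\lfloor n/(4q)\rfloor\ge k$ blocks of $q$ vertices on each side of a bipartition. Fix a simple $k$-regular bipartite graph on the blocks, and join each adjacent pair of blocks by an independent uniform perfect matching. Let $A$ be the adjacency matrix of the resulting $k$-regular graph. Unused vertices stay isolated.

We claim that each entry $A_{uv}$ can be recovered with probability $1-\delta$. For the Laplacian, the query $\one_u+\one_v$ has value $2k-2A_{uv}$, and the allowed error is less than $1$.

For the pseudoinverse, add $9k$ vertices adjacent to every vertex of every block. Let $\Lambda=10k$ and $b=\one_u-\one_v$. The entries of $(\Lambda I-A)^{-1}b$ sum to zero, so extending this vector by zeros solves $L_Gz=b$. Therefore
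\[
b^\top L_G^+b=\frac2\Lambda-\frac{2A_{uv}}{\Lambda^2}+\frac{(Ab)^\top(\Lambda I-A)^{-1}(Ab)}{\Lambda^2}.
\]
Since $\|Ab\|^2\le2k$ and $\|A\|\le k$, the last term lies in $[0,2/(9\Lambda^2)]$. The allowed error is at most $3\eps/\Lambda\le1/(2\Lambda^2)$. This proves the claim.

By Fano's inequality, the mutual information is at least $gk\,(\log q!-q^2h(\delta))$. If $\delta$ is below a small absolute constant, take $q=\lfloor\delta^{-1/2}\rfloor$, which gives $\Omega(nk\log(1/\delta))$. Otherwise take $q=2$. Each matching is then determined by one entry, so the information is at least $gk(1-h(1/3))=\Omega(nk)$. Both choices satisfy $4kq\le n$.
\end{proof}

\begin{lemma}[The Additive Terms]\label{lem:lb2}
Sketches for cut queries to $L_G$ need $\Omega(n\log\log(nW))$ bits. Sketches of $L_G^+$ need $\Omega(n\log n+n\log\log(nW))$ bits.
\end{lemma}

\begin{proof}
In a balanced bipartite graph, the weighted degrees on one side can be set independently to any integers in $[1,W\lfloor n/2\rfloor]$. Choose them uniformly among the $\kappa=\Theta(\log(nW))$ powers of four in this range. A singleton cut query recovers each of them with probability $2/3$. By Fano's inequality, the information is at least $\lfloor n/2\rfloor(\frac23\log\kappa-1)$. This proves the first claim.

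For $L_G^+$, apply the same argument to the resistances of a matching whose weights are random powers of four. This gives $\Omega(n\log\log W)$ once $W$ exceeds an absolute constant. It remains to prove $\Omega(n\log n)$.

Fix an unweighted path $p_0,p_1,\dots$ on half of the vertices. Attach each other vertex $u$ as a leaf at position $\sum_{j=1}^t\xi_{u,j}4^j$, where $t=\Theta(\log n)$ and the $\xi_{u,j}$ are independent uniform bits. Let $i=\sum_{l>j}\xi_{u,l}4^l$. The effective resistance between $u$ and $p_i$ is at least $4^j$ if $\xi_{u,j}=1$, and less than $4^j/3$ otherwise. So the sketch and the higher bits of $u$ determine $\xi_{u,j}$ with probability $2/3$. By the chain rule, the information is at least $\lfloor n/2\rfloor\,t\,(1-h(1/3))$.
\end{proof}

Lemmas~\ref{lem:lb1} and~\ref{lem:lb2} complete the proofs of Theorems~\ref{thm:main} and~\ref{thm:pinv}. We finish with graphical sketches.

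\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:graph}]
Let
\[
k=\big\lfloor\min\{\log_4(1/(2\delta)),\ (6\eps)^{-2}\}\big\rfloor,\qquad s=\lfloor\sqrt k/(3\eps)\rfloor .
\]
In the stated range, $k=\Theta(\log(1/\delta))$ and $2\le2k\le s\le n$. Let $G$ consist of $\lfloor n/s\rfloor$ disjoint cliques of size $s$. Let $H$ be a graphical sketch of $G$, and put $M=L_H-L_G$.

Fix disjoint sets $U,U'$ of $k$ vertices in one clique. With probability at least $1/2$, the sketch is correct on all $4^k$ sign vectors supported on $U\cup U'$. Each such vector has $Q_G(x)\le2ks$. By polarization, $|y^\top Mz|\le\eps ks\le k^{3/2}/3$ for all sign vectors $y$ on $U$ and $z$ on $U'$.

Suppose that $H$ omits $a_u$ of the edges from $u\in U$ to $U'$. Each omitted edge gives an entry $M_{uv}=1$. For uniform $z$, Khintchine's inequality yields
\[
\frac{k^{3/2}}3\ge\E_z\sum_{u\in U}|(Mz)_u|\ge\sum_{u\in U}\sqrt{a_u/2}\ge\frac{\sum_ua_u}{\sqrt{2k}} .
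\]
So on this event $H$ keeps at least half of the $k^2$ edges between $U$ and $U'$. Averaging over $U$ and $U'$ shows that $H$ keeps at least a quarter of the edges of $G$ in expectation. This is $\Omega(ns)=\Omega(n\sqrt{\log(1/\delta)}/\eps)$ edges.
\end{proof}

\end{document}
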